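\documentclass[12pt]{amsart}
\begin{document}

\title{MINKOWSKI'S SECOND THEOREM FOR LATTICE BASES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a symmetric convex body and $\Lambda$ a lattice in ${\mathbf R}^n$. Minkowski's second theorem gives linearly independent vectors $b_1,\ldots,b_n\in\Lambda$ with
$$\|b_1\|_K\cdots\|b_n\|_K\leq C^n\,\frac{\det\Lambda}{|K|},\leqno(\ast)$$
where $C=2$. If the $b_i$ are required to form a basis of $\Lambda$, the classical estimate of Mahler and Weyl has $2\,n!$ in place of $C^n$. We prove that $(\ast)$ holds for a basis, with an absolute constant $C$. This is optimal for every $K$, up to the value of $C$. As consequences, every Euclidean lattice has a basis with orthogonality defect at most $(Cn)^{n/2}$, and the covering form of the discrete John theorem of Tao and Vu holds with the factor $(Cn)^n$. Both orders are best possible.
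\end{abstract}

\maketitle

\section{Introduction}

{\it Notation}. Throughout, $K$ is an origin-symmetric convex body in ${\mathbf R}^n$, $\|\cdot\|=\|\cdot\|_K$ is its norm and $K^o$ is its polar. We write $|\cdot|$ for both volume and the Euclidean norm, and $D_n$ for the Euclidean unit ball. Lattices have full rank in the space under consideration.

For a lattice $\Lambda$, let $\lambda_1(\Lambda)\leq\ldots\leq\lambda_n(\Lambda)$ be the successive minima and $\mu(\Lambda)=\max_x\min_{v\in\Lambda}\|x-v\|$ the covering radius, all with respect to $K$. Our main parameter is
$$V=V(K,\Lambda)=\frac{\det\Lambda}{|K|}.$$
It does not change when the same invertible linear map is applied to $K$ and $\Lambda$. A system of lattice vectors is {\it primitive} if it is part of a basis of $\Lambda$.

\bigskip

{\it Results}. The reduction theory of lattices with respect to a general norm rests on the following facts (see [Ma], [W], [Ca], [GL]):

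\medskip

\noindent{\bf Theorem A} ({\it Minkowski, Mahler, Weyl}). {\it One has $\lambda_1\cdots\lambda_n\leq 2^nV$. Moreover, $\Lambda$ has a basis with $\|b_i\|\leq\max\{1,i/2\}\lambda_i$ for all $i$, and hence}
$$\|b_1\|\cdots\|b_n\|\leq 2\,n!\;V(K,\Lambda).\leqno(1.1)$$

Thus the passage from independent vectors to a basis costs a factor $n^{n+o(n)}$. In the Euclidean case, Korkin--Zolotarev bases reduce this cost to $n^{n/2+o(n)}$ [LLS]. To our knowledge these are the best orders known. A superexponential cost cannot be avoided in any argument which compares the basis with the successive minima (Remark 4.3). We show that it disappears when the basis is compared directly with the volume:

\medskip

\noindent{\bf Theorem B} ({\it Minkowski's second theorem for bases}). {\it For every symmetric convex body $K$ and every lattice $\Lambda$ in ${\mathbf R}^n$ there is a basis $b_1,\ldots,b_n$ of $\Lambda$ such that
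$$\|b_1\|_K\cdots\|b_n\|_K\leq C^n\,\frac{\det\Lambda}{|K|},$$
where $C$ is an absolute constant.}

\medskip

By the Minkowski--Hlawka theorem, every $K$ admits a lattice with $\lambda_1^n\geq V$. So Theorem B is sharp for each individual body, apart from the value of $C$, which we do not try to optimize.

\medskip

Our main application concerns the integer points of a convex body. By a {\it progression} in $\Lambda$ we mean a set
$$P=\Big\{\sum_{i\leq d}z_ia_i:\ z_i\in{\mathbf Z},\ |z_i|\leq N_i\Big\}$$
with linearly independent $a_1,\ldots,a_d\in\Lambda$. The discrete John theorem of Tao and Vu [TV] implies that $K\cap\Lambda$ lies in a progression with at most $n^{O(n^2)}\#(K\cap\Lambda)$ points. Van Hintum and Keevash [HK] lowered the factor to $O(n)^{3n}$, and a further improvement was recently obtained by Solunov [So]; see [BH] for related questions. The best upper bound we are aware of is $O(n)^{2n}$, which is what (1.1) gives. We determine the correct order:

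\medskip

\noindent{\bf Theorem C} ({\it Sharp covering by a progression}). {\it For every $K$ and $\Lambda$ there is a progression $P\supseteq K\cap\Lambda$ in $\Lambda$ with
$$\#P\leq(Cn)^n\,\#(K\cap\Lambda).$$
The factor $(Cn)^n$ cannot be replaced by any number smaller than $n!$.}

\medskip

One step of the proof has a counterpart in the paper of Giannopoulos and Milman [GM] on low $M^{\ast}$-estimates for coordinate subspaces. The principle used there is that a bound on volume becomes a uniform bound once a proportion $\theta$ of the dimensions is given up, at the price of a power of order $1/\theta$ [GM, Lemma 4.2 and Theorem 4.4]. We prove a lattice form of this principle (Lemma 3.1) and apply it with $\theta\simeq n^{-1/10}$. The price is then very large. However, it enters only as a bound on the primes which can prevent a vector from extending a primitive system, and these primes can be sieved out. We borrow from [GM] the truncation of $K$ by a ball (their Lemma 3.1). The argument of Section 4 resembles the iterated logarithm scheme of that lemma and the grouping of coordinates according to size (their Theorem 2.2).

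In Section 2 we construct the random lattice vector to which the sieve is applied. The main new point is Lemma 2.3: growth of a certain entropy at one scale forces this vector to be spread out modulo every prime. Section 3 proves Theorem B when $\mu/\lambda_1$ is not too large, and Section 4 removes this restriction. The applications are in Section 5.

\medskip

We use the following standard facts. First, $V\leq\mu^n$ and $\lambda_n\leq2\mu$. Next, let $E$ be a subspace spanned by vectors of $\Lambda$. We denote by $\Lambda/E$ and $K/E$ the images of $\Lambda$ and $K$ in ${\mathbf R}^n/E$, which carries the quotient norm. Clearly $\mu(\Lambda/E)\leq\mu(\Lambda)$. The central section is the largest among the parallel sections of $K$, and so
$$V(K\cap E,\Lambda\cap E)\;V(K/E,\Lambda/E)\leq V(K,\Lambda).\leqno(1.2)$$
Every $\bar b\in\Lambda/E$ has a lift $b\in\Lambda$ with
$$\|b\|\leq\|\bar b\|+\mu(\Lambda\cap E).\leqno(1.3)$$
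A basis of $\Lambda\cap E$, together with arbitrary lifts of a basis of $\Lambda/E$, is a basis of $\Lambda$. We write $\log$ for the logarithm to base $2$. The letters $c,C$ stand for positive absolute constants whose values may change from line to line.

\section{Entropy of sublattices}

Let $n\geq2$. We first replace the uniform distribution on $K$ by one which is self-similar and has good concentration.

\medskip

\noindent{\bf Lemma 2.1.} {\it After a suitable linear transformation of $K$, there is a random vector $U$ with a positive continuous density $\phi$ such that:

{\rm(i)} ${\mathbf E}\|U\|\leq4$ and $\phi\leq C^n/|K|$.

{\rm(ii)} $U=W+\frac12U'$, where $W$ and $U'$ are independent and $U'$ has the same distribution as $U$.

{\rm(iii)} $\phi(u+v)\leq e^{\sqrt n|v|}\phi(u)$ for all $u,v\in{\mathbf R}^n$.

{\rm(iv)} If $f$ is $1$-Lipschitz for the Euclidean norm and $t>0$, then}
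$${\mathbf P}\big(f(U)\leq{\mathbf E}f(U)-t\big)\leq C\exp(-ct/\log^2n).$$

\noindent{\it Proof:} Let $g$ be a standard Gaussian vector. By the theorems of Figiel, Tomczak-Jaegermann and Pisier ([FT]; see [P, Chapter 3]), we may place $K$ so that
$${\mathbf E}\|g\|_K\;{\mathbf E}\|g\|_{K^o}\leq Cn\log n.$$
Let $G$ have the density $2^{-n}\exp(-\sum|x_i|)$. The coordinates of $G$ are independent and symmetric, and the largest of their moduli has mean at most $C\log n$. Hence ${\mathbf E}\|G\|\leq C\log n\;{\mathbf E}\|g\|$ by the contraction principle. Dilate $K$ so that ${\mathbf E}\|G\|=1$. Then ${\mathbf E}\|g\|_{K^o}\leq Cn\sigma$, where $\sigma=\log^2n$.

Sudakov's inequality [P, Chapter 5] states that $K$ is covered by at most $\exp(C({\mathbf E}\|g\|_{K^o}/R)^2)$ translates of $RD_n$. Take $R=\sigma\sqrt n$. By the Brunn--Minkowski inequality, no translate of $RD_n$ meets $K$ in a larger volume than $RD_n$ does. Therefore $|K\cap RD_n|\geq c^n|K|$, and
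$$\int_Ke^{-|x|^2/2\sigma^2}dx\geq e^{-n/2}c^n|K|.\leqno(2.1)$$
Let $Y$ have density proportional to ${\mathbf 1}_K(x)e^{-|x|^2/2\sigma^2}$. By (2.1) this density is at most $C^n/|K|$. With independent copies $Y_i,G_i$ of $Y,G$, set
$$U=\sum_{i=0}^{\infty}2^{-i}(Y_i+G_i).$$
The series converges in $L_1$ and almost surely. Property (ii) and the bound ${\mathbf E}\|U\|\leq4$ are immediate. The law of $U$ is a mixture of translates of the law of $Y$, which gives the rest of (i). It is also a mixture of translates of the law of $G$, which gives (iii), positivity and continuity.

Finally, $Y$ satisfies the Poincar\'e inequality ${\rm Var}f\leq\kappa\,{\mathbf E}|\nabla f|^2$ with $\kappa=\sigma^2$ [BL], and $G$ satisfies it with $\kappa=4$. By tensorization, all partial sums of the series satisfy it with $\kappa=\frac43(\sigma^2+4)$. The Poincar\'e inequality implies ${\mathbf E}\exp(c|f-{\mathbf E}f|/\sqrt\kappa)\leq C$ for $1$-Lipschitz $f$ ([GrM]; see [L, Chapter 3]). Fatou's lemma transfers this to $U$, and (iv) follows. \qed

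\medskip

Fix such a $U$. For a lattice $\Gamma$ we define
$$\rho_\Gamma(u)=\sum_{v\in\Gamma}\phi(u+v),\qquad H(\Gamma)={\mathbf E}\log\frac{\rho_\Gamma(U)}{\phi(U)}.$$
The function $\rho_\Gamma$ is a probability density on ${\mathbf R}^n/\Gamma$. By (iii) it is finite everywhere, and both $\ln\rho_\Gamma$ and $\ln\phi$ are $\sqrt n$-Lipschitz. In particular $H(\Gamma)$ is finite. It is the entropy of $U$ conditioned on its class modulo $\Gamma$.

Following the images of the dilates of $K$ in ${\mathbf R}^n/\Gamma$ is the idea of Minkowski's own proof. The properties below are in the spirit of entropic sumset calculus [T]; compare [RS] for related inequalities on Gaussian sums over lattices.

\medskip

\noindent{\bf Lemma 2.2.} {\it Let $\Gamma'\subseteq\Gamma$ be lattices in ${\mathbf R}^n$. Then:

{\rm(a)} $0\leq H(\Gamma)-H(\Gamma')\leq\log[\Gamma:\Gamma']$.

{\rm(b)} $H(\frac12\Gamma)-H(\Gamma)\geq H(\Gamma)-H(2\Gamma)$.

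{\rm(c)} $H(\Gamma)\geq-\log V(K,\Gamma)-Cn$.

{\rm(d)} If $\lambda_1(\Gamma)\geq1$, then $H(\Gamma)\leq8n$.}

\medskip

\noindent{\it Proof:} For a finite family $a=(a_w)$ of nonnegative numbers with sum $s$, put $\Phi(a)=\sum_wa_w\log(s/a_w)$. We have
$$H(\Gamma)-H(\Gamma')=\int_{{\mathbf R}^n/\Gamma}\Phi\Big(\big(\rho_{\Gamma'}(u+w)\big)_{w\in\Gamma/\Gamma'}\Big)\,du.\leqno(2.2)$$
Here $s=\rho_\Gamma(u)$ and $0\leq\Phi\leq s\log[\Gamma:\Gamma']$, which proves (a).

Denote the right-hand side of (2.2) by ${\mathcal F}(\phi;\Gamma,\Gamma')$. Since $\Phi$ is concave, ${\mathcal F}$ is concave in $\phi$. It is also invariant under translations of $\phi$. By (ii), $\phi$ is a mixture of translates of $\tilde\phi(x)=2^n\phi(2x)$. Hence
$${\mathcal F}(\phi;\tfrac12\Gamma,\Gamma)\geq{\mathcal F}(\tilde\phi;\tfrac12\Gamma,\Gamma)={\mathcal F}(\phi;\Gamma,2\Gamma),$$
and this is (b).

Jensen's inequality gives ${\mathbf E}\log\rho_\Gamma(U)=\int_{{\mathbf R}^n/\Gamma}\rho_\Gamma\log\rho_\Gamma\geq-\log\det\Gamma$. Together with $\phi\leq C^n/|K|$ this yields (c).

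If $\lambda_1(\Gamma)\geq1$, the bodies $u+v+\frac12K$, $v\in\Gamma$, have disjoint interiors. Thus, for every $u$,
$$\sum_{v\in\Gamma}e^{-n\|u+v\|}\leq\frac{2^ne^{n/2}}{|K|}\int e^{-n\|y\|}dy=\frac{2^ne^{n/2}n!}{n^n}\leq(2\sqrt e)^n.$$
Using Jensen's inequality again, we obtain
$${\mathbf E}\ln\frac{\rho_\Gamma(U)e^{-n\|U\|}}{\phi(U)}\leq\ln\int\rho_\Gamma(u)e^{-n\|u\|}du\leq n\ln(2\sqrt e).$$
Since ${\mathbf E}\|U\|\leq4$, (d) follows. \qed

\medskip

By (a) and (d), $H(t\Gamma)$ is bounded as $t$ ranges over a compact subset of $(0,\infty)$.

The next lemma is the heart of the matter. Its hypothesis involves a single scale, while its conclusion holds for primes of any size. As in the study of sums of dilates [Bu], the dilation by $p$ is reached by repeated doubling.

\medskip

\noindent{\bf Lemma 2.3.} {\it Assume that a lattice $\Gamma$ and a number $\beta$ satisfy
$$H(t\Gamma)\leq H(\Gamma)-\beta\log t+1,\qquad1\leq t\leq2.\leqno(2.3)$$
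Let $E$ be a subspace of dimension $k\leq\beta$ spanned by vectors of $\Gamma$. Then, for every prime $p$, the lattice $\Gamma_p=(\Gamma\cap E)+p\Gamma$ satisfies}
$$H(\Gamma)-H(\Gamma_p)\geq\frac{\beta-k}{2}-1.$$

\noindent{\it Proof:} Put $\delta=H(\Gamma)-H(\Gamma_p)$, and write $p=2^jt$ with an integer $j\geq1$ and $1\leq t<2$. We estimate $H(2^{-j}\Gamma_p)$ from both sides.

Since $2\Gamma_p\subseteq2\Gamma$, Lemma 2.2(a) and (2.3) give
$$H(\Gamma_p)-H(2\Gamma_p)\geq H(\Gamma)-\delta-H(2\Gamma)\geq\beta-1-\delta.$$
By Lemma 2.2(b), each further halving of $\Gamma_p$ increases $H$ by at least this amount. So
$$H(2^{-j}\Gamma_p)\geq H(\Gamma)-\delta+j(\beta-1-\delta).\leqno(2.4)$$
On the other hand $[\Gamma_p:p\Gamma]=p^k$, which means that $2^{-j}\Gamma_p$ contains $t\Gamma$ with index $p^k$. Using (2.3) and $k\leq\beta$, we get
$$H(2^{-j}\Gamma_p)\leq H(t\Gamma)+k(j+\log t)\leq H(\Gamma)+1+kj.\leqno(2.5)$$
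Comparison of (2.4) and (2.5) shows that $(j+1)\delta\geq j(\beta-k)-(j+1)$. It remains to note that $j/(j+1)\geq\frac12$. \qed

\medskip

Concentration now turns this entropy bound into a bound on probabilities.

\medskip

\noindent{\bf Lemma 2.4.} {\it For every lattice $\Gamma$ there is a random vector $X\in\Gamma$ such that ${\mathbf E}\|X\|\leq8$ and, for every lattice $\Gamma'\subseteq\Gamma$,}
$${\mathbf P}(X\in\Gamma')\leq C\exp\Big(-c\,\frac{H(\Gamma)-H(\Gamma')}{\sqrt n\log^2n}\Big).$$

\noindent{\it Proof:} Given $U$, let $X=v$ with probability $\phi(U+v)/\rho_\Gamma(U)$, $v\in\Gamma$. This resamples $U$ within its coset, so $U+X$ has the same distribution as $U$. Consequently ${\mathbf E}\|X\|\leq8$.

The function $F=\log(\rho_\Gamma/\rho_{\Gamma'})$ is nonnegative and $3\sqrt n$-Lipschitz, and $F(U)$ has mean $\delta=H(\Gamma)-H(\Gamma')$. We have
$${\mathbf P}(X\in\Gamma')={\mathbf E}\,2^{-F(U)}\leq2^{-\delta/2}+{\mathbf P}(F(U)\leq\delta/2),$$
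and Lemma 2.1(iv) completes the proof. \qed

\section{The case of a short range of scales}

The quotient of $\Lambda$ by the span of a primitive system may contain extremely short vectors. A short vector of $\Lambda$ may then be divisible, in this quotient, by an extremely large prime. The following lattice analogue of [GM, Lemma 4.2] limits this effect at the cost of $r$ dimensions.

\medskip

\noindent{\bf Lemma 3.1.} {\it Assume that $\lambda_1(\Lambda)\geq1$. Let $T\geq1$, and let $b_1,\ldots,b_k$ be a primitive system with $\|b_i\|\leq T$. If $r\geq1$ is an integer and $k+r<n$, then there is a subspace $E$ spanned by vectors of $\Lambda$, containing $b_1,\ldots,b_k$, such that}
$$\dim E\leq k+r,\qquad\lambda_1(\Lambda/E)\geq(nT)^{-2n/r}.$$

\noindent{\it Proof:} In this proof only, we use a Euclidean norm for which $\|x\|\leq|x|\leq\sqrt n\|x\|$ (John's theorem). Put $\varepsilon=(nT)^{-n/r}$ and $E_0={\rm span}\{b_1,\ldots,b_k\}$. If the orthogonal projection of $\Lambda$ onto $E_i^\perp$ has a nonzero vector of Euclidean length less than $\varepsilon$, we adjoin a shortest one to $E_i$ to form $E_{i+1}$. Otherwise we stop and set $E=E_i$.

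Suppose that $r$ steps are carried out. Then
$$\det(\Lambda\cap E_r)<(\sqrt nT)^k\varepsilon^r\leq n^{-n/2}.$$
But $\Lambda\cap E_r$ has rank $m\leq n$ and Euclidean minimum at least $1$. By Minkowski's first theorem its determinant is at least $m^{-m/2}\geq n^{-n/2}$, a contradiction. Hence the process stops earlier, and $\lambda_1(\Lambda/E)\geq\varepsilon/\sqrt n\geq(nT)^{-2n/r}$. \qed

\medskip

For the rest of this section, $n$ is larger than a suitable absolute constant $n_0$, the body $K$ is placed as in Lemma 2.1, and $\lambda_1(\Lambda)=1$. We fix
$$J=\lfloor n^{1/10}\rfloor,\qquad r=\lfloor n^{9/10}\rfloor,$$
and define, for real $x$, integer $j$ and $\beta\geq0$,
$$\eta(x)=H(2^{-x}\Lambda),\qquad A_j(\beta)=\sup_{0\leq u\leq1}\big(\eta(j-u)+\beta u\big).$$
Each $A_j$ is a finite, nondecreasing, $1$-Lipschitz function of $\beta$.

\medskip

\noindent{\bf Lemma 3.2.} {\it Let $1\leq j\leq J$, let $b_1,\ldots,b_k$ be a primitive system with $\|b_i\|\leq2^{j+4}$, and put $\beta=k+2r$. If
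$$A_j(\beta)>A_{j-1}(\beta)+\beta,\leqno(3.1)$$
then there is $b\in\Lambda$ with $\|b\|\leq2^{j+4}$ such that $b_1,\ldots,b_k,b$ is primitive.}

\medskip

\noindent{\it Proof:} Lemma 2.2(a) gives $\eta(x)\leq\eta(x-1)+n$. Hence (3.1) forces $\beta<n$.

Let $\psi(x)=\eta(x)-\beta x$. Condition (3.1) says that the supremum of $\psi$ over $[j-1,j]$ exceeds its supremum over $[j-2,j-1]$. Choose $x\in[j-1,j]$ at which $\psi$ is within $1$ of the former supremum. Then $\psi(x-u)\leq\psi(x)+1$ for all $u\in[0,1]$. In other words, $\Gamma=2^{-x}\Lambda$ satisfies (2.3).

Apply Lemma 3.1 with $T=2^{J+4}$ to obtain a subspace $E$, and note that $\beta-\dim E\geq r$. By Lemma 2.3, every lattice $\Gamma_p=(\Gamma\cap E)+p\Gamma$ satisfies $H(\Gamma)-H(\Gamma_p)\geq r/2-1$. Thus the random vector $X\in\Gamma$ of Lemma 2.4 obeys
$${\mathbf P}(X\in\Gamma_p)\leq C\exp(-cn^{2/5}/\log^2n)\leqno(3.2)$$
for every prime $p$. Set
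$$p_0=T(nT)^{2n/r}\leq\exp(Cn^{1/5}).$$
For $n\geq n_0$, the sum of the probabilities (3.2) over $p\leq p_0$ is less than $\frac12$, while ${\mathbf P}(\|X\|\leq16)\geq\frac12$. We may therefore fix a value of $X$ which has $\|X\|\leq16$ and belongs to no $\Gamma_p$ with $p\leq p_0$.

Let $b=2^xX$. Then $b\in\Lambda$ and $\|b\|\leq2^{j+4}\leq T$. The image $\bar b$ of $b$ in $\Lambda/E$ is divisible by no prime $p\leq p_0$; in particular it is nonzero. It is not divisible by a prime $p>p_0$ either, because that would give
$$0<\|\bar b/p\|<T/p_0\leq\lambda_1(\Lambda/E).$$
So $\bar b$ is a primitive vector of $\Lambda/E$. Since $b_1,\ldots,b_k\in E$, the image of $b$ in $\Lambda/{\rm span}\{b_1,\ldots,b_k\}$ is primitive as well, which is the assertion. \qed

\medskip

\noindent{\bf Theorem 3.3.} {\it There are absolute constants $n_0$ and $\gamma_0$ such that, if $n\geq n_0$ and $\mu(\Lambda)\leq2^{n^{1/20}}\lambda_1(\Lambda)$, then $\Lambda$ has a basis with}
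$$\|b_1\|\cdots\|b_n\|\leq2^{\gamma_0n}\,V(K,\Lambda).$$

\noindent{\it Proof:} By homogeneity and linear invariance, we may assume that we are in the setting above. We build a primitive system in stages $j=1,\ldots,J$, starting from the empty one. At stage $j$ we adjoin vectors of norm at most $2^{j+4}$ for as long as this is possible. Let $k_j$ be the size of the system at the end of stage $j$. Put $\beta_j=k_j+2r$ for $j\geq1$, and $\beta_0=0$.

Since stage $j$ has ended, (3.1) fails for $\beta=\beta_j$. Hence
$$A_j(\beta_j)\leq A_{j-1}(\beta_j)+\beta_j\leq A_{j-1}(\beta_{j-1})+(\beta_j-\beta_{j-1})+\beta_j.$$
We sum over $j$, and use $A_0(0)\leq8n$ (Lemma 2.2(d)), $\beta_J\leq3n$ and $rJ\leq n$. This gives
$$\eta(J)\leq A_J(\beta_J)\leq13n+\sum_{j=1}^Jk_j.$$
By Lemma 2.2(c), $\eta(J)\geq nJ-\log V-Cn$. We arrive at
$$\sum_{j=1}^J(n-k_j)\leq\log V+Cn.\leqno(3.3)$$
Write $k=k_J$. As $\log V\leq n\log\mu(\Lambda)\leq n^{21/20}$, it follows from (3.3) that
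$$n-k\leq Cn^{19/20}.\leqno(3.4)$$

It remains to complete the system. Let $F={\rm span}\{b_1,\ldots,b_k\}$. We have $\mu(\Lambda/F)\leq\mu(\Lambda)\leq2^J$, so by Theorem A the lattice $\Lambda/F$ has a basis with norms at most $n2^J$. Also $\mu(\Lambda\cap F)\leq\frac12\sum_{i\leq k}\|b_i\|\leq n2^{J+3}$. Lifting by (1.3), we obtain a basis $b_1,\ldots,b_n$ of $\Lambda$ with $\|b_i\|\leq n2^{J+4}$ for $i>k$.

Let $m_i$ be the number of $j\in\{1,\ldots,J\}$ with $k_j<i$. For $i\leq k$, the vector $b_i$ was chosen at stage $m_i+1$, so $\log\|b_i\|\leq m_i+5$. For $i>k$ we have $m_i=J$, so $\log\|b_i\|\leq m_i+4+\log n$. Finally $\sum_im_i=\sum_j(n-k_j)$. Using (3.3) and (3.4), we conclude that
$$\sum_{i=1}^n\log\|b_i\|\leq\sum_{j=1}^J(n-k_j)+5n+(n-k)\log n\leq\log V+Cn.\qed$$

\section{General case: estimate in terms of the volume}

Let $\gamma(n)$ be the least number such that every pair $K,\Lambda$ in dimension $n$ admits a basis with $\prod\|b_i\|\leq2^{\gamma(n)n}V$. It is finite by Theorem A, and we must show that it is bounded. We cut the lattice into pieces according to scale. Each piece is either covered by Theorem 3.3 or has very small rank.

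\medskip

\noindent{\bf Lemma 4.1.} {\it For all sufficiently large $n$,}
$$\gamma(n)\leq\max\Big\{\gamma_0,\ \max_{m\leq\log^{80}n}\gamma(m)\Big\}+\frac{4}{\log n}.$$

\noindent{\it Proof:} Call the maximum on the right $\gamma'$. As in Korkin--Zolotarev reduction for a general norm [LS], choose successively a basis $v_1,\ldots,v_n$ of $\Lambda$ such that the image of $v_i$ is a shortest nonzero vector of $\Lambda/E_{i-1}$. Here $E_0=\{0\}$ and $E_i={\rm span}\{v_1,\ldots,v_i\}$. Put $d_i=\lambda_1(\Lambda/E_{i-1})$. Modulo ${\mathbf Z}v_i$, each point of $E_i$ is within distance $d_i/2$ of $E_{i-1}$. By induction,
$$\mu(\Lambda\cap E_i)\leq\tfrac12(d_1+\ldots+d_i).\leqno(4.1)$$

Set $a_i=\log\max_{j\leq i}d_j$, $q=\lceil\log n\rceil$ and $\ell=q^3$. Averaging over $y\in[0,\ell)$, we find a $y$ for which the set
$${\mathcal B}=\{i\leq n:\ a_i\in y+\ell{\mathbf Z}+[0,2q)\}$$
has at most $2qn/\ell=2n/q^2$ elements. We partition the indices into the classes
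$$I_\nu=\{i\leq n:\ y+\nu\ell\leq a_i<y+(\nu+1)\ell\},\qquad\nu\in{\mathbf Z}.$$

Since $(a_i)$ is nondecreasing, a nonempty class has the form $I=I_\nu=\{s+1,\ldots,s+m\}$. With $T=2^{y+\nu\ell}$ we have
$$d_j<T\ \ (j\leq s),\qquad d_{s+1}\geq T,\qquad d_j<2^\ell T\ \ (j\leq s+m).\leqno(4.2)$$
Consider the lattice $\Lambda_I=(\Lambda\cap E_{s+m})/E_s$ and the body $K_I=(K\cap E_{s+m})/E_s$. By (4.1) and (4.2),
$$\lambda_1(\Lambda_I)\geq T,\qquad\mu(\Lambda_I)\leq2^{\ell+q}T.$$
If $m>\log^{80}n$ and $n$ is large, then $m\geq n_0$ and $m^{1/20}\geq\ell+q$, so Theorem 3.3 applies. Otherwise we use the definition of $\gamma(m)$. In both cases $\Lambda_I$ has a basis $(\bar b_i)_{i\in I}$ with
$$\prod_{i\in I}\|\bar b_i\|\leq2^{\gamma'm}\,V(K_I,\Lambda_I).\leqno(4.3)$$

By (1.3), (4.1) and (4.2), there are lifts $b_i\in\Lambda\cap E_{s+m}$ with $\|b_i\|\leq\|\bar b_i\|+nT/2$. Taken over all classes, these form a basis of $\Lambda$. Call $i\in I$ {\it short} if $\|\bar b_i\|<n^2T$. Since $\|\bar b_i\|\geq T$ for every $i\in I$, we have
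$$\frac{\|b_i\|}{\|\bar b_i\|}\leq n\ \ \hbox{if $i$ is short},\qquad\frac{\|b_i\|}{\|\bar b_i\|}\leq1+\frac1n\ \ \hbox{otherwise}.\leqno(4.4)$$

\noindent{\it Claim:} The class $I$ contains at most $h=\#(I\cap{\mathcal B})$ short indices.

We may assume that $h<m$. The set $I\cap{\mathcal B}$ consists of the first $h$ elements of $I$. So $s+h+1$ is the first index at which $a_i\geq\log T+2q$, and $d_{s+h+1}\geq n^2T$. It follows that each vector of $\Lambda\setminus E_{s+h}$ is at distance at least $n^2T$ from $E_{s+h}$, and a fortiori from $E_s$. Thus the $\bar b_i$ with short index lie in the $h$-dimensional space $E_{s+h}/E_s$. They are linearly independent, and the Claim follows.

\medskip

Repeated use of (1.2) gives $\prod_IV(K_I,\Lambda_I)\leq V$. Combining this with (4.3), (4.4) and the Claim, we obtain
$$\prod_{i=1}^n\|b_i\|\leq e\,n^{2n/q^2}\,2^{\gamma'n}V\leq2^{(\gamma'+4/\log n)n}\,V.\qed$$

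\medskip

\noindent{\bf Theorem 4.2.} {\it The sequence $\gamma(n)$ is bounded; that is, Theorem B holds.}

\medskip

\noindent{\it Proof:} Choose $n_1$ so that, for $n\geq n_1$, Lemma 4.1 applies and $2\log^{80}n\leq\sqrt{2n}$. Choose $B\geq\gamma_0+32$ so large that
$$\gamma(n)\leq B-\frac{16}{\log(2n)}\leqno(4.5)$$
for all $n<n_1$. Let $n\geq n_1$, and assume (4.5) in all smaller dimensions. For $m\leq\log^{80}n$ we have $\log(2m)\leq\frac12\log(2n)$. So the maximum in Lemma 4.1 is at most $B-32/\log(2n)$. Since $4/\log n\leq16/\log(2n)$, inequality (4.5) holds for $n$ too. \qed

\medskip

\noindent{\bf Remark 4.3.} In Theorem B one cannot replace $V$ by $\lambda_1\cdots\lambda_n$. For large $n$, the Gilbert--Varshamov bound provides a binary linear code ${\mathcal C}\subseteq\{0,1\}^n$ of dimension at least $n/2$ and minimum weight at least $n/10$. Let $\Lambda={\mathbf Z}^n+\frac12{\mathcal C}$, with the $\ell_1$-norm. All its successive minima are equal to $1$. A basis must generate $\Lambda/{\mathbf Z}^n\cong{\mathcal C}$, so at least $n/2$ of its vectors lie outside ${\mathbf Z}^n$. Each of these has norm at least $n/20$. Hence every basis satisfies
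$$\|b_1\|\cdots\|b_n\|\geq(n/20)^{n/2}\,\lambda_1\cdots\lambda_n.$$

\section{Integer points inside a convex body: applications}

\noindent{\it Proof of Theorem C:} The case $K\cap\Lambda=\{0\}$ is trivial. Passing to a subspace, we may assume that $K\cap\Lambda$ spans ${\mathbf R}^n$. Then every nonzero vector $y$ of the dual lattice $\Lambda^\ast$ has a nonzero integer inner product with some point of $K\cap\Lambda$, and so $\|y\|_{K^o}\geq1$.

Apply Theorem B to $K^o$ and $\Lambda^\ast$. By the Bourgain--Milman inequality $|K||K^o|\geq(c/n)^n$ [BM], we get a basis $y_1,\ldots,y_n$ of $\Lambda^\ast$ for which the numbers $N_i=\|y_i\|_{K^o}\geq1$ satisfy
$$\prod_{i=1}^nN_i\leq\frac{C^n}{|K^o|\det\Lambda}\leq(Cn)^n\frac{|K|}{\det\Lambda}.\leqno(5.1)$$
Let $a_1,\ldots,a_n$ be the dual basis of $\Lambda$, and let $P$ be the progression with steps $a_i$ and bounds $N_i$. If $x=\sum z_ia_i\in K\cap\Lambda$, then $|z_i|=|\langle x,y_i\rangle|\leq N_i$. Thus $K\cap\Lambda\subseteq P$, and $\#P\leq3^n\prod N_i$.

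By averaging, some translate of $\frac12K$ contains at least $2^{-n}|K|/\det\Lambda$ lattice points. Subtracting one of them from all of them, we see that $\#(K\cap\Lambda)\geq2^{-n}|K|/\det\Lambda$. The upper bound now follows from (5.1).

For the lower bound we use the cross-polytope, as in [BH]; see also [So]. Let $\Lambda={\mathbf Z}^n$ and $K=\{x:\sum|x_i|\leq N\}$, with $N$ a positive integer. The steps of a progression $P\supseteq K\cap{\mathbf Z}^n$ generate ${\mathbf Z}^n$, so they form a basis. The vectors $y_i$ of the dual basis are integral and nonzero, and $P$ contains the vertices of $K$. Hence $N_i\geq N\|y_i\|_\infty\geq N$ and $\#P\geq(2N+1)^n$. On the other hand, $\#(K\cap{\mathbf Z}^n)=(1+o(1))(2N)^n/n!$ as $N\to\infty$. \qed

\medskip

We close with two special cases of Theorem B. Since $|D_n|\geq(c/n)^{n/2}$, the choice $K=D_n$ gives:

\medskip

\noindent{\bf Fact I}: {\it Every lattice $\Lambda$ in Euclidean space ${\mathbf R}^n$ has a basis with}
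$$|b_1|\cdots|b_n|\leq(Cn)^{n/2}\det\Lambda.$$

The estimate in [LLS] has order $n^{n+o(n)}$. By the Minkowski--Hlawka theorem, there are lattices in which every basis has $|b_1|\cdots|b_n|\geq(cn)^{n/2}\det\Lambda$.

\medskip

Next, let $A$ be an integer $m\times N$ matrix of rank $m<N$, and let $\Delta$ be the greatest common divisor of its $m\times m$ minors. The lattice ${\mathbf Z}^N\cap\ker A$ has determinant $\Delta^{-1}\sqrt{\det(AA^T)}$ [BV]. The section of $[-1,1]^N$ by $\ker A$ has volume at least $2^{N-m}$ [Va]. Therefore:

\medskip

\noindent{\bf Fact II}: {\it The group of integer solutions of $Ax=0$ has a basis $x_1,\ldots,x_{N-m}$ with}
$$\prod_{i=1}^{N-m}\|x_i\|_\infty\leq C^{N-m}\,\Delta^{-1}\sqrt{\det(AA^T)}.$$

Bombieri and Vaaler [BV] proved this inequality, without the factor $C^{N-m}$, for linearly independent solutions. Passing from these to a basis by means of Theorem A would cost a factor $(N-m)!/2^{N-m-1}$.

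\begin{thebibliography}{GrM}

\bibitem[BH]{BH} S. L. Berg and M. Henk, {\it On a discrete John-type theorem}, arXiv:1904.05280.

\bibitem[BV]{BV} E. Bombieri and J. Vaaler, {\it On Siegel's lemma}, Invent. Math. 73 (1983), 11--32.

\bibitem[BM]{BM} J. Bourgain and V. D. Milman, {\it New volume ratio properties for convex symmetric bodies in ${\mathbf R}^n$}, Invent. Math. 88 (1987), 319--340.

\bibitem[BL]{BL} H. J. Brascamp and E. H. Lieb, {\it On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. 22 (1976), 366--389.

\bibitem[Bu]{Bu} B. Bukh, {\it Sums of dilates}, Combin. Probab. Comput. 17 (2008), 627--639.

\bibitem[Ca]{Ca} J. W. S. Cassels, {\it An Introduction to the Geometry of Numbers}, Springer, 1959.

\bibitem[FT]{FT} T. Figiel and N. Tomczak-Jaegermann, {\it Projections onto Hilbertian subspaces of Banach spaces}, Israel J. Math. 33 (1979), 155--171.

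\bibitem[GM]{GM} A. A. Giannopoulos and V. D. Milman, {\it Low $M^{\ast}$-estimates on coordinate subspaces}, J. Funct. Anal. 147 (1997), 457--484. Numbering refers to the 1996 arXiv version.

\bibitem[GrM]{GrM} M. Gromov and V. D. Milman, {\it A topological application of the isoperimetric inequality}, Amer. J. Math. 105 (1983), 843--854.

\bibitem[GL]{GL} P. M. Gruber and C. G. Lekkerkerker, {\it Geometry of Numbers}, 2nd ed., North-Holland, 1987.

\bibitem[HK]{HK} P. van Hintum and P. Keevash, {\it Sharp bounds for the Tao--Vu discrete John's theorem}, arXiv:2309.12386.

\bibitem[LLS]{LLS} J. C. Lagarias, H. W. Lenstra, Jr. and C. P. Schnorr, {\it Korkin--Zolotarev bases and successive minima of a lattice and its reciprocal lattice}, Combinatorica 10 (1990), 333--348.

\bibitem[L]{L} M. Ledoux, {\it The Concentration of Measure Phenomenon}, Amer. Math. Soc., 2001.

\bibitem[LS]{LS} L. Lov\'asz and H. E. Scarf, {\it The generalized basis reduction algorithm}, Math. Oper. Res. 17 (1992), 751--764.

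\bibitem[Ma]{Ma} K. Mahler, {\it On Minkowski's theory of reduction of positive definite quadratic forms}, Quart. J. Math. 9 (1938), 259--262.

\bibitem[P]{P} G. Pisier, {\it The Volume of Convex Bodies and Banach Space Geometry}, Cambridge Univ. Press, 1989.

\bibitem[RS]{RS} O. Regev and N. Stephens-Davidowitz, {\it An inequality for Gaussians on lattices}, SIAM J. Discrete Math. 31 (2017), 749--757.

\bibitem[So]{So} D. Solunov, {\it Improved bounds for a discrete John-type theorem}, arXiv:2607.08937.

\bibitem[T]{T} T. Tao, {\it Sumset and inverse sumset theory for Shannon entropy}, Combin. Probab. Comput. 19 (2010), 603--639.

\bibitem[TV]{TV} T. Tao and V. Vu, {\it John-type theorems for generalized arithmetic progressions and iterated sumsets}, Adv. Math. 219 (2008), 428--449.

\bibitem[Va]{Va} J. D. Vaaler, {\it A geometric inequality with applications to linear forms}, Pacific J. Math. 83 (1979), 543--553.

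\bibitem[W]{W} H. Weyl, {\it On geometry of numbers}, Proc. London Math. Soc. (2) 47 (1942), 268--289.

\end{thebibliography}

\end{document}
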